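\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\H}{\mathbb H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
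\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Nodal domains of Maass newforms of prime power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a real-valued Hecke--Maass cuspidal newform of level $N=p^n$ and trivial character, with Laplace eigenvalue in a fixed compact subset of $(1/4,\infty)$. We prove that $f$ has at least $N^{1/2+\delta}$ nodal domains once $n$ is large, where $\delta>0$ is independent of $p$ and $f$. To our knowledge, no lower bound that tends to infinity with the level and holds for every newform was known before.

More generally, we show that $f$ approximates any prescribed eigenfunction on the hyperbolic plane with nearby eigenvalue, up to scaling, on at least $N^{1/2+\delta}$ disjoint balls. The same is true for holomorphic newforms. The main ingredient is an exact formula for the $p$-adic Whittaker newform, which shows that the first Fourier coefficients of $f$ at a random cusp have asymptotically independent phases.
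\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{The main result}
Let $f$ be a real-valued Hecke--Maass cuspidal newform for $\Gamma_0(N)$, with trivial character and Laplace eigenvalue $\lambda>1/4$. Write $\NN(f)$ for its number of \emph{nodal domains}, the connected components of $\{z\in Y_0(N): f(z)\neq0\}$. We are interested in $\NN(f)$ when $N$ grows and $\lambda$ stays bounded.

Berry's random wave model \cite{berry}, in the level aspect form proposed by Abert, Bergeron and Le Masson \cite{ABL}, suggests that $f$ looks locally like a Gaussian eigenfunction on the hyperbolic plane. One then expects $\NN(f)$ to be comparable to the area of $Y_0(N)$. However, we know of no bound valid for every newform beyond the trivial $\NN(f)\ge2$. In particular, it appears to have been open whether $\NN(f)$ must tend to infinity along some sequence of levels. We settle this for high prime powers, with a polynomial rate.

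\begin{theorem*}(Theorem \ref{t:nodal})
Let $I\subset(1/4,\infty)$ be compact. There is a $\delta>0$ such that
$$\NN(f)\ge N^{1/2+\delta}$$
whenever $\lambda\in I$ and $N=p^n$ with $p$ prime and $n\ge1/\delta$.
\end{theorem*}

The surface $Y_0(p^n)$ has $O(N^{1/2})$ cusps, so the bound exceeds the number of cusps by a power of $N$. Each domain that we construct lies in an embedded ball of bounded radius. Such domains cannot exist when $\lambda\le1/4$, because the first Dirichlet eigenvalue of a bounded domain in the hyperbolic plane is larger than $1/4$.

We deduce the theorem from an approximation property, Theorem \ref{t:approx}. Fix a real eigenfunction $h$ on the hyperbolic plane and a ball $B$. Then every newform as above, with eigenvalue close enough to that of $h$, is close to a multiple of $h$ on at least $N^{1/2+\delta}$ disjoint copies of $B$. The proof also applies to holomorphic newforms of fixed weight. It shows, for instance, that these have at least $N^{1/2+\delta}$ simple zeros (Corollary \ref{c:zeros}).

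We do not reach the expected order of magnitude, which is $N$. Our domains lie in a neighbourhood of the cusps that makes up a vanishing proportion of the area. The constant $\delta$ comes from a compactness argument, and we have not computed it.

\subsection{Organization of this paper}
The rest of Section \ref{s:intro} reviews earlier work and outlines the method. Section \ref{s:local} is local: there we compute the Whittaker newform on lower triangular matrices and prove that its values are asymptotically independent. Section \ref{s:global} contains the global argument.

\subsection{Large eigenvalue versus large level}
Lower bounds for nodal counts have mostly been studied on a fixed surface as $\lambda\to\infty$. Here Bogomolny and Schmit \cite{BS} predicted that the count is asymptotically proportional to $\lambda$, and Nazarov and Sodin \cite{NS} proved such a law for random spherical harmonics. For even Hecke--Maass forms on the modular surface, Ghosh, Reznikov and Sarnak \cite{GRS} found $\gg\lambda^{1/2}$ nodal domains high in the cusp. Assuming the Lindel\"of hypothesis, they also found $\gg\lambda^{1/24-\eps}$ domains meeting a compact set. Jang and Jung \cite{JJ} used quantum unique ergodicity to show unconditionally that the count tends to infinity on arithmetic triangle surfaces. Recently Zenz \cite{zenz} obtained $\gg\lambda^{1/12-\eps}$ domains meeting a fixed segment on the modular surface.

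These arguments count sign changes along the fixed set of a reflection and then appeal to topology. On a surface of genus $g$, a total of $r$ sign changes yields $r/2+1-g$ nodal domains \cite[Section 2.1]{GRS}. The term $g$ is harmless on a fixed surface. In the level aspect it has order $N$, which is as large as the expected answer. We therefore construct small closed nodal curves directly, as in the barrier method of \cite{NS}. This requires a source of randomness inside a single form.

\subsection{Fourier expansions at a random cusp}
Let $Q$ be a power of $p$ slightly larger than $N^{1/2}$, and put
$$\sigma_v=\begin{pmatrix}1&0\\Qv&1\end{pmatrix},\qquad v\bmod N/Q.$$
The Fourier coefficients of $f(\sigma_vz)$ are governed by the $p$-adic Whittaker newform. Saha \cite{saha} bounded the support and mean size of this function by means of the local functional equation and the conductors of twists. Assing \cite{assing} gave integral representations for it and analysed them by stationary phase. We use both techniques. Explicit formulas for the same function also underlie Fischer's recent work \cite{fischer} on $L^4$-norms in the depth aspect.

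At the cusps $\sigma_v\infty$ the outcome is very simple. The $m$th coefficient of $f(\sigma_vz)$ is the $m$th coefficient of $f$ times a root of unity $\zeta_m(v)$, whose phase is an explicit power series in $v/m$. Because this series has infinitely many non-zero terms, the $\zeta_m$ with $m\le N^{\theta}$ imitate independent random variables. The number of moments that match tends to infinity as $\theta\to0$. The independence of Kloosterman sums to prime power moduli in \cite{RR} is a result of the same kind.

\subsection{Gaussian limits and their support}
At height $1/H$, the Fourier expansion has about $H$ significant terms. If $H\to\infty$ with $H=N^{o(1)}$, we are thus in the setting of a central limit theorem. Making a deterministic eigenfunction Gaussian by randomizing the base point is an idea of Bourgain \cite{bourgain} for the torus; see also \cite{BW}. A central limit theorem for short sums of Hecke eigenvalues against nearly independent exponential sums appears in \cite{FGKM}.

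The covariance of the limit depends on the distribution of $\lambda_f(m)^2$ for $m\asymp H$. In such short ranges no asymptotic formula is known, so we cannot identify the limit. Instead we choose $H$ so that a limit exists, and we use the Hecke relations to show that its spectral measure has many points of support in a dyadic interval. This is enough to approximate any eigenfunction. In the large eigenvalue aspect, approximation properties of this kind go by the name of inverse localization; see \cite{EGP}. Finally, a given approximation needs only boundedly many moments, and this lets us take $H$ to be a small power of $N$.

\subsection{Notations}
We write $\H$ for the upper half plane, $z=x+iy$ for a point of it, and $\Delta=y^2(\partial_x^2+\partial_y^2)$. A function $h$ has eigenvalue $\lambda$ if $\Delta h+\lambda h=0$. We put $e(x)=e^{2\pi ix}$ and $Y_0(N)=\Gamma_0(N)\backslash\H$. Throughout,
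$$N=p^n,\qquad Q=p^{\lceil n/2\rceil+8},$$
so that $p^8N^{1/2}\le Q\le p^9N^{1/2}$. We always assume that $n$ exceeds a suitable absolute constant. All newforms are cuspidal and have trivial character. No constant depends on $p$.

\section{Local calculations}\label{s:local}

\subsection{Preliminaries}
In this section $|\cdot|$ denotes the $p$-adic absolute value on $\overline{\Q}_p$, and $|\cdot|_\infty$ the usual one on $\C$. Let $\psi$ be a character of $\Q_p$ with kernel $\Z_p$. We give $\Z_p$ volume one, and write
$$a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad n^+(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad n^-(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$

Let $\pi$ be a generic irreducible unitary representation of $\GL_2(\Q_p)$ with trivial central character and conductor $N$. Let $W_\pi$ be the newform in its $\psi$-Whittaker model, with $W_\pi(1)=1$. Since $n\ge2$, the corresponding vector $y\mapsto W_\pi(a(y))$ of the Kirillov model is the characteristic function $\mathbf 1_{\Z_p^\times}$.

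Let $C_j=\frac1{j+1}\binom{2j}{j}$ be the Catalan numbers. For $D\in\Q_p$ with $|D|=N$, define
\begin{equation}\label{e:Phi}
\Phi_D(\tau)=\sum_{j\ge0}\frac{C_j}{2j+1}\,D^{j+1}\tau^{2j+1},\qquad\tau\in Q\Z_p.
\end{equation}
The series converges because $|D\tau^2|\le p^{-16}$.

\subsection{Our goal}
The global argument uses the following two propositions.

\begin{proposition}\label{p:whit}
There is a $D\in\Q_p$ with $|D|=N$ such that
$$W_\pi\big(a(y)n^-(x)\big)=\begin{cases}\psi\big(-\Phi_D(x/y)\big)&\text{if }y\in\Z_p^\times,\\0&\text{otherwise,}\end{cases}$$
for all $x\in Q\Z_p$ and $y\in\Q_p^\times$.
\end{proposition}

For an integer $m$ prime to $p$ and $v\in\Z_p$, put
\begin{equation}\label{e:zeta}
\zeta_m(v)=W_\pi\big(a(m)n^-(-Qv)\big)=\psi\big(\Phi_D(Qv/m)\big).
\end{equation}
This depends only on $v$ modulo $N/Q$, and $\zeta_{-m}=\overline{\zeta_m}$.

\begin{proposition}\label{p:indep}
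Let $K\ge1$ be an integer, put $\theta=1/(100K^2)$, and suppose that $n$ is large in terms of $K$. Let $m_1,\dots,m_d\le N^\theta$ be distinct positive integers prime to $p$, where $d\ge1$. Let $k_1,\dots,k_d$ be non-zero integers with $\sum_i|k_i|_\infty\le K$. Then
$$\Big|\int_{\Z_p}\prod_{i=1}^d\zeta_{m_i}(v)^{k_i}\,dv\Big|_\infty\le N^{-\theta}.$$
\end{proposition}

\subsection{The inducing character}
A twist of the Steinberg representation with trivial central character has conductor at most $p^6$. Non-dihedral supercuspidal representations occur only for $p=2$. They come from the finitely many extensions of $\Q_2$ with group $A_4$ or $S_4$, so only finitely many of them have trivial central character (see \cite{BH}). As $n$ is large, $\pi$ is therefore attached to a character $\xi$ of $E^\times$, where $E$ is a quadratic \'etale algebra over $\Q_p$. The principal series $\chi\boxplus\chi^{-1}$ corresponds to $E=\Q_p\times\Q_p$ and $\xi=(\chi,\chi^{-1})$.

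Let $\Tr$, $\Nr$ and $z\mapsto\bar z$ be the trace, norm and conjugation of $E$. Let $\|z\|$ be the maximum of $|\iota(z)|$ over the two $\Q_p$-algebra maps $\iota:E\to\overline{\Q}_p$. The maximal order is $\OO=\{z:\|z\|\le1\}$, and the different $\mathfrak d$ satisfies $\mathfrak d^{-1}\subset p^{-2}\OO$. If $\mathfrak f$ is the conductor of $\xi$, then $\Nr(\mathfrak f\mathfrak d)=N\Z_p$.

\begin{lemma}\label{l:b}
There is a $b\in E$ with $\Tr b=0$ and $b\OO=(\mathfrak f\mathfrak d)^{-1}$ such that
\begin{equation}\label{e:xi}
\xi(u)=\psi(\Tr(b\log u))\qquad\text{for all }u\in1+p^4\OO.
\end{equation}
\end{lemma}

\begin{proof}
The logarithm maps $1+\mathfrak a$ isomorphically onto $\mathfrak a$ for each ideal $\mathfrak a\subset p^2\OO$. Hence \eqref{e:xi} holds on $1+p^2\OO$ for some $b\in E$. As $\pi$ has trivial central character, $\xi$ has order at most two on $\Q_p^\times$, so it is trivial on $1+p^3\Z_p$. This gives $\Tr b\in p^{-3}\Z_p$. We may therefore replace $b$ by $b-\frac12\Tr b$ without affecting \eqref{e:xi} on $1+p^4\OO$.

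For an ideal $\mathfrak a\subset p^4\OO$, it follows that $\xi$ is trivial on $1+\mathfrak a$ exactly when $b\mathfrak a\subset\mathfrak d^{-1}$. Since $n$ is large, we have $\mathfrak f\subset p^5\OO$, and so $b\mathfrak f=\mathfrak d^{-1}$.
\end{proof}

Fix such a $b$ and put $D=\Nr b=-b^2$. Then $|D|=N$, and $\|bz\|=N^{1/2}\|z\|$ for all $z\in E$.

\begin{lemma}\label{l:w}
There is a constant $c_\pi\neq0$ with the following property. If $\phi$ is a compactly supported function on $\Q_p^\times$ that is invariant under $1+(N/Q)\Z_p$, then in the Kirillov model
$$(\pi(w)\phi)(y)=c_\pi\int_{b\OO^\times}\xi^{-1}(z)\,\psi(\Tr z)\,\phi\big(\Nr(z)/y\big)\,d^\times z.$$
\end{lemma}

\begin{proof}
Both sides are invariant under $1+(N/Q)\Z_p$. So it suffices to compare their Mellin transforms at the quasi-characters $\mu$ trivial on this group. For such $\mu$, the character $\mu\circ\Nr$ is trivial on $1+(N/Q)\OO$. Since $\mathfrak f\subset p(N/Q)\OO$, the product $\xi\cdot(\mu\circ\Nr)$ still has conductor $\mathfrak f$. The $L$-factors of $\pi\otimes\mu^{\pm1}$ are thus trivial, and the local functional equation \cite{JL} reads
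$$\int_{\Q_p^\times}(\pi(w)\phi)(y)\,\mu^{-1}(y)\,d^\times y=\eps(\tfrac12,\pi\otimes\mu,\psi)\int_{\Q_p^\times}\phi(y)\mu(y)\,d^\times y$$
in the range of convergence. Up to a factor independent of $\mu$, the $\eps$-factor here is that of $\xi\cdot(\mu\circ\Nr)$ with respect to $\psi\circ\Tr$. The latter is a Gauss sum, so
$$\eps(\tfrac12,\pi\otimes\mu,\psi)=c_\pi\int_{b\OO^\times}\xi^{-1}(z)\,\mu^{-1}(\Nr z)\,\psi(\Tr z)\,d^\times z$$
with $c_\pi\ne0$ independent of $\mu$. The two Mellin transforms therefore agree.
\end{proof}

\subsection{Proof of Proposition \ref{p:whit}}
We have $n^-(x)=w\,n^+(-x)\,w^{-1}$ and $\pi(w^{-1})=\pi(w)$. By Lemma \ref{l:w}, $\pi(w)\mathbf 1_{\Z_p^\times}$ is a multiple of the characteristic function of $\{y:|y|=N\}$. The operator $\pi(n^+(-x))$ multiplies it by $\psi(-xy)$, and the result is invariant under $1+(N/Q)\Z_p$. A second application of the lemma gives
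$$W_\pi\big(a(y)n^-(x)\big)=c\,\mathbf 1_{\Z_p^\times}(y)\,I(x/y),\qquad I(\tau)=\int_{b\OO^\times}\xi^{-1}(z)\,\psi(\Tr z-\tau\Nr z)\,d^\times z,$$
with $c$ independent of $x$ and $y$. Taking $x=0$ shows that $cI(0)=1$. It remains to prove that $I(\tau)=\psi(-\Phi_D(\tau))I(0)$ for $\tau\in Q\Z_p$.

Put $\alpha=D\tau\sum_{j\ge0}C_j(D\tau^2)^j$. The quadratic equation for the generating function of the Catalan numbers gives
\begin{equation}\label{e:alpha}
\alpha=\tau(\alpha^2+D)=\tau\Nr(b+\alpha),\qquad\text{and we have}\quad|\alpha|\le p^{-8}N^{1/2}.
\end{equation}
In particular $b+\alpha\in b\OO^\times$. Substituting $z=(b+\alpha)u$, we find that
\begin{equation}\label{e:IJ}
I(\tau)=\xi^{-1}(b+\alpha)\,\psi(\alpha)\,J(\alpha),
\end{equation}
where
$$J(\alpha)=\int_{\OO^\times}\xi^{-1}(u)\,\psi\big(\Tr(bu)-\alpha\Nr(u-1)\big)\,d^\times u.$$

We claim that $J(\alpha)=J(0)$. Let $r=\lceil n/4\rceil+1$ and $s\in p^r\OO$. Then $\xi(1+s)=\psi(\Tr(bs))$ by \eqref{e:xi}, and $|\alpha\Nr s|\le1$. So replacing $u$ by $u(1+s)$ multiplies the integrand by $\psi(\Tr(s\beta))$, where
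$$\beta=b(u-1)-\alpha u(\bar u-1),\qquad\|\beta\|=N^{1/2}\|u-1\|.$$
The coset $u(1+p^r\OO)$ therefore contributes nothing unless $\beta\in p^{-r}\mathfrak d^{-1}$. Hence we may restrict both $J(\alpha)$ and $J(0)$ to the set where $\|u-1\|\le p^{r+2}N^{-1/2}$, which is a union of such cosets. On this set $\|u-1\|\le p^4N^{-1/4}$, so $|\alpha\Nr(u-1)|\le1$ by \eqref{e:alpha}. The two integrands agree there, which proves the claim.

Now \eqref{e:IJ} and \eqref{e:xi} give $I(\tau)=\psi(g)I(0)$, where
$$g=\alpha-\Tr\big(b\log(1+\alpha/b)\big).$$
This is a convergent power series in $\tau$ without constant term. From $\Tr\big(b/(b+\alpha)\big)=2D/(\alpha^2+D)$ and $\tau=\alpha/(\alpha^2+D)$ we obtain
$$\frac{dg}{d\tau}=\frac{\alpha^2-D}{\alpha^2+D}\cdot\frac{(\alpha^2+D)^2}{D-\alpha^2}=-\frac{\alpha}{\tau}=-\Phi_D'(\tau).$$
Thus $g=-\Phi_D(\tau)$, as required. \qed

\subsection{Proof of Proposition \ref{p:indep}}
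The integrand is $\psi(\Psi(v))$ with $\Psi(v)=\sum_ik_i\Phi_D(Qv/m_i)$. By \eqref{e:Phi},
\begin{equation}\label{e:Psi}
\Psi'(v)=DQ\sum_{j\ge0}C_jS_j\,(DQ^2)^jv^{2j},\qquad S_j=\sum_{i=1}^dk_i\,m_i^{-2j-1}.
\end{equation}
Here $p^{-17}\le|DQ^2|\le p^{-16}$ and $p^{-9}N^{1/2}\le|DQ|\le p^{-8}N^{1/2}$.

Put $S=\max_{j<d}|S_j|$. The sequence $S_j$ satisfies the linear recurrence with characteristic polynomial $\prod_i(X-m_i^{-2})$, which is monic over $\Z_p$. Hence $|S_j|\le S$ for all $j$. The numbers $m_i^{-2}$ are distinct, so by the Vandermonde determinant some $S_j$ with $j<d$ is non-zero. Its numerator is an integer of size at most $KN^{2K^2\theta}=KN^{1/50}$. Therefore $S\ge K^{-1}N^{-1/50}$.

For $j<d\le K$ we have $|C_j|\ge4^{-K}\ge p^{-2K}$. So the largest absolute value $A$ of a coefficient of \eqref{e:Psi} satisfies
$$A\ge|DQ|\,S\,p^{-19K}.$$
The coefficients with $j\ge2K$ have absolute value at most $|DQ|\,S\,p^{-32K}<A$. By the Weierstrass preparation theorem, there are $d'<4K$ and $\gamma_1,\dots,\gamma_{d'}\in\overline{\Q}_p$ such that
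\begin{equation}\label{e:weier}
|\Psi'(v)|=A\prod_{i=1}^{d'}|v-\gamma_i|\qquad(v\in\Z_p).
\end{equation}

Let $r=\lceil n/4\rceil$. For $v\in\Z_p$ and $s\in p^r\Z_p$, Taylor's formula gives
$$|\Psi(v+s)-\Psi(v)-s\Psi'(v)|\le|DQ|\max_{j\ge2}|s^j/j|\le|DQ|\,p^{1-2r}\le1.$$
Hence the integral over $v+p^r\Z_p$ vanishes if $|\Psi'(v)|>p^r$. For $n$ large in terms of $K$,
$$p^r/A\le K\,p^{19K+10}N^{1/50-1/4}\le N^{-1/5}.$$
By \eqref{e:weier}, each of the remaining $v$ lies within $N^{-1/(20K)}$ of some $\gamma_i$. These $v$ form a set of measure at most $4KN^{-1/(20K)}$, which is less than $N^{-\theta}$ for large $n$. \qed

\section{Nodal domains of global newforms}\label{s:global}

From here on, $|\cdot|$ is the usual absolute value.

\subsection{Statement of results}

\begin{theorem}\label{t:nodal}
For each compact $I\subset(1/4,\infty)$ there is a $\delta>0$ with the following property. Every real-valued Hecke--Maass newform of level $N=p^n$, with $n\ge1/\delta$ and eigenvalue in $I$, has at least $N^{1/2+\delta}$ nodal domains on $Y_0(N)$.
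\end{theorem}

For the approximation theorem we treat two cases together.
\begin{itemize}
\item[(M)] We fix $\lambda_0>1/4$ and a function $h:\H\to\R$ with eigenvalue $\lambda_0$. The form $f$ is a real-valued Hecke--Maass newform with eigenvalue $\lambda=\frac14+t^2>\frac14$.
\item[(H)] We fix an even integer $k\ge2$ and a holomorphic function $h$ on $\H$. The form $f$ is a normalized holomorphic newform of weight $k$.
\end{itemize}
For $g\in\SL_2(\R)$, let $f|g$ be the usual slash action, of weight $0$ or $k$ respectively. Conditions on $\lambda$ are to be ignored in case (H).

\begin{theorem}\label{t:approx}
Let $h$ be as in \textup{(M)} or \textup{(H)}, let $B\subset\H$ be a closed ball, and let $\eps>0$. There is a $\delta>0$ with the following property. Suppose that $f$ has level $N=p^n$ with $n\ge1/\delta$, and that $|\lambda-\lambda_0|\le\delta$. Then there are at least $N^{1/2+\delta}$ elements $g\in\SL_2(\R)$ such that
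\begin{equation}\label{e:approx}
\sup_{z\in B}\big|c\,(f|g)(z)-h(z)\big|<\eps\quad\text{for some }c>0,
\end{equation}
and such that the balls $gB$ project injectively onto pairwise disjoint subsets of $Y_0(N)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:nodal}]
Let $\lambda_0=\frac14+t_0^2\in I$. Take for $h$ the spherical function $P_{-1/2+it_0}(\cosh\rho)$, where $\rho$ is the hyperbolic distance to $i$. Then $h(i)=1$. Since $t_0$ is real and non-zero, $h$ oscillates as $\rho\to\infty$, so it is negative on the boundary of some ball $B$ centred at $i$.

If $\eps$ is small and \eqref{e:approx} holds, then $f$ is positive at the centre of $gB$ and negative on its boundary. Each $gB$ thus contains a nodal domain, and these domains are distinct on $Y_0(N)$. This proves the bound for $\lambda$ in a neighbourhood of $\lambda_0$. Finitely many such neighbourhoods cover $I$.
\end{proof}

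\begin{corollary}\label{c:zeros}
For each even $k\ge2$ there is a $\delta>0$ such that every holomorphic newform of weight $k$ and level $N=p^n$, with $n\ge1/\delta$, has at least $N^{1/2+\delta}$ simple zeros on $Y_0(N)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t:approx} with $h(z)=z-i$ and $B$ centred at $i$, and use Rouch\'e's theorem.
\end{proof}

\subsection{Fourier expansions and disjoint strips}
For $u>0$, define
$$\kappa_u(z)=\begin{cases}y^{1/2}K_{it}(2\pi uy)\,e(ux)&\text{in case (M),}\\ u^{(k-1)/2}y^{k/2}\,e(uz)&\text{in case (H).}\end{cases}$$
In both cases
\begin{equation}\label{e:scale}
\kappa_u(x_0+z/U)=U^{-1/2}e(ux_0)\,\kappa_{u/U}(z)\qquad(x_0\in\R,\ U>0).
\end{equation}
For $z$ in a compact set and $\lambda$ near $\lambda_0$, there is a constant $C$ with
\begin{equation}\label{e:decay}
|\kappa_u(z)|\le Ce^{-u/C}\qquad(u>0).
\end{equation}

Let $\lambda_f(m)$ be the normalized Hecke eigenvalues. They are real, and they vanish when $p\mid m$. The bounds of Kim--Sarnak \cite{KS} and Deligne \cite{deligne} give
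\begin{equation}\label{e:KS}
\lambda_f(m)\ll m^{1/8}
\end{equation}
with an absolute implied constant.

In case (M), after multiplying $f$ by a real constant, we have $f=\Re\big(\eta\sum_{m\ge1}\lambda_f(m)\kappa_m\big)$ with $\eta\in\{\pm1,\pm i\}$. We take the constant positive and put $\RR(Z)=\Re(\eta Z)$ and $k=0$. In case (H) we put $\RR(Z)=Z$. For $v\in\Z$, let $\sigma_v=n^-(Qv)\in\SL_2(\Z)$. Let $\zeta_m(v)$ be given by \eqref{e:zeta}, where $\pi$ is the component at $p$ of the automorphic representation generated by $f$. Here $\psi$ is the component at $p$ of the standard adelic character, whose real component is $e(x)$. Terms with $p\mid m$ are omitted from all sums.

\begin{lemma}\label{l:fourier}
We have
$$y^{k/2}(f|\sigma_v)(z)=\RR\Big(\sum_{m\ge1}\lambda_f(m)\,\zeta_m(v)\,\kappa_m(z)\Big).$$
\end{lemma}

\begin{proof}
The adelic lift of $f$ is left invariant under $\GL_2(\Q)$ and right invariant under $\GL_2(\Z_\ell)$ for every prime $\ell\ne p$. Left translation by $\sigma_v$ at the real place therefore has the same effect as right translation by $n^-(-Qv)$ at $p$. In the Whittaker expansion, this replaces the factor $W_\pi(a(m))$ of the term indexed by $m\in\Q^\times$ with $W_\pi(a(m)n^-(-Qv))$. By Proposition \ref{p:whit} both factors are supported on $m\in\Z_p^\times$, where their ratio is $\psi(\Phi_D(Qv/m))$. In case (M), the terms $m$ and $-m$ remain complex conjugates because $\zeta_{-m}=\overline{\zeta_m}$.
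\end{proof}

\begin{lemma}\label{l:strips}
Let $\mathcal S=\{z\in\H:0<x<1,\ y>1/Q\}$. The sets $\sigma_v\mathcal S$ with $0\le v<N/Q$ project injectively onto pairwise disjoint subsets of $Y_0(N)$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\sigma_vz=\sigma_{v'}z'$ with $\gamma\in\Gamma_0(N)$ and $z,z'\in\mathcal S$. Then $\gamma'=\sigma_{v'}^{-1}\gamma\sigma_v$ lies in $\Gamma_0(Q)$ and sends $z$ to $z'$. If its lower left entry were non-zero, we would have $\Im z\cdot\Im z'\le Q^{-2}$. So $\gamma'$ acts as an integer translation, and hence $\gamma'=\pm1$. Thus $z=z'$ and $\sigma_{v'-v}\in\Gamma_0(N)$, which forces $v=v'$.
\end{proof}

\subsection{The choice of height}

\begin{definition}
For $H$ a power of two, let $V=\sum_{H\le m<2H}\lambda_f(m)^2$. We call $H$ a \emph{regular scale} for $f$ if $V\ge H^{2/5}$ and the measure
$$\nu_{f,H}=\frac1V\sum_{m\ge1}\lambda_f(m)^2\,\delta_{m/H}$$
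on $(0,\infty)$ satisfies
\begin{equation}\label{e:regular}
\nu_{f,H}\big([2^i,2^{i+1})\big)\le\max(2^{i/4},2^{3i})\qquad\text{for all }i\in\Z.
\end{equation}
Here $\delta_u$ is the unit mass at $u$.
\end{definition}

The next lemma is a version of the classical selection of P\'olya peaks.

\begin{lemma}\label{l:regular}
If $X$ exceeds an absolute constant, then every $f$ has a regular scale in $[X^{1/20},X]$.
\end{lemma}

\begin{proof}
Put $V_j=\sum_{2^j\le m<2^{j+1}}\lambda_f(m)^2$ for $j\ge0$. By \eqref{e:KS}, $V_j\ll2^{5j/4}$.

For a lower bound, consider the primes $\ell\neq p$ in $[2^{j/2},2^{(j+1)/2})$. For large $j$ there are $P\gg2^{j/2}/j$ of them. If at least half satisfy $|\lambda_f(\ell)|<1/2$, then $V_j\gg P$ because $\lambda_f(\ell^2)=\lambda_f(\ell)^2-1$. Otherwise the products of two distinct primes give $V_j\gg P^2$. So $V_j\ge2^{2j/5}$ for all $j$ beyond an absolute constant.

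Let $J=\lfloor\frac12\log_2X\rfloor$ and $\omega_j=\min(2^{-(j-J)/4},2^{-3(j-J)})$. Choose $j\ge0$ to maximize $V_j\omega_j$. Then
$$V_{j+i}/V_j\le\omega_j/\omega_{j+i}\le\max(2^{i/4},2^{3i})\qquad(i\ge-j),$$
which is \eqref{e:regular} for $H=2^j$. Moreover $2^{5j/4}\omega_j\gg V_j\omega_j\ge V_J\ge2^{2J/5}$. For large $J$ this forces $J/7\le j\le2J$. Hence $X^{1/20}\le H\le X$ and $V_j\ge H^{2/5}$.
\end{proof}

\subsection{Reduction to a statement about a random cusp}
For $x_0\in\R$ and $T>0$, let $g_{x_0,T}\in\SL_2(\R)$ be the matrix with positive diagonal that acts by $z\mapsto x_0+z/T$. The remaining subsections prove the following.

\begin{proposition}\label{p:key}
Given $h$, $B$ and $\eps$, there is a $\delta_1\in(0,1/4]$ with the following property. Suppose that $n\ge1/\delta_1$ and $|\lambda-\lambda_0|\le\delta_1$. Let $H$ be a regular scale for $f$ with $1/\delta_1\le H\le N^{\delta_1}$, and let $x_0\in\R$. Then there is a $U\in[1,1/\delta_1]$ such that $g=\sigma_v\,g_{x_0,UH}$ satisfies \eqref{e:approx} for at least $\delta_1N/Q$ integers $0\le v<N/Q$.
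\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:approx}]
Choose $A\ge1$ with $B\subset\{|x|<A,\ y>1/A\}$, and let $n$ be large in terms of $A$ and $\delta_1$. Lemma \ref{l:regular} provides a regular scale $H\in[N^{\delta_1/20},N^{\delta_1}]$. Apply Proposition \ref{p:key} at each of the points
$$x_0=(2j+1)A/H,\qquad0\le j<\lfloor H/(2A)\rfloor.$$
The resulting sets $x_0+B/(UH)$ are pairwise disjoint, since $U\ge1$. They lie in $\mathcal S$, since $\delta_1/(AH)>1/Q$. By Lemma \ref{l:strips}, we obtain at least
$$\delta_1\Big\lfloor\frac H{2A}\Big\rfloor\frac NQ\ \ge\ \delta_1\Big\lfloor\frac{N^{\delta_1/20}}{2A}\Big\rfloor N^{1/2-9/n}\ \ge\ N^{1/2+\delta_1/40}$$
elements $g$ with the required properties.
\end{proof}

\subsection{The Gaussian limit}\label{s:gauss}
Consider a sequence of triples $(f,H,x_0)$, with $H$ a regular scale for $f$, along which
\begin{equation}\label{e:seq}
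n\to\infty,\qquad\lambda\to\lambda_0,\qquad H\to\infty,\qquad\frac{\log H}{\log N}\to0.
\end{equation}
We suppress the index of the sequence. Passing to a subsequence, we may assume that $\eta$ is constant, and that $p$ is constant or tends to infinity. By \eqref{e:regular}, we may also assume that $\nu_{f,H}$ converges vaguely on $(0,\infty)$ to a measure $\nu$. Then $\nu([1,2])\ge1$. In statements about the limit, $\kappa_u$ is formed with the eigenvalue $\lambda_0$.

Let $v$ be uniformly distributed modulo $N/Q$, and define the random function
$$Z(z)=V^{-1/2}\sum_{m\ge1}\lambda_f(m)\,e(mx_0)\,\zeta_m(v)\,\kappa_{m/H}(z).$$
By Lemma \ref{l:fourier} and \eqref{e:scale}, for every $U>0$ we have
\begin{equation}\label{e:fZ}
\RR\big(Z(z/U)\big)=(H/V)^{1/2}\,y^{k/2}\,(f|\sigma_vg_{x_0,UH})(z).
\end{equation}

\begin{proposition}\label{p:clt}
For each closed ball $B'\subset\H$, the function $Z$ converges in distribution in $C(B',\C)$ to a centred complex Gaussian field $G$ with
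$$\E\,G(z)G(z')=0,\qquad\E\,G(z)\overline{G(z')}=\int_0^\infty\kappa_u(z)\overline{\kappa_u(z')}\,d\nu(u).$$
\end{proposition}

\begin{proof}
By \eqref{e:decay} and \eqref{e:KS}, the terms with $m>H^2$ contribute $o(1)$, uniformly in $v$ and on compact sets. We discard them.

Fix finitely many $z_j\in\H$ and $c_j\in\C$, and put $F(u)=\sum_jc_j\kappa_u(z_j)$. Then
$$\Re\sum_jc_jZ(z_j)=\Re\sum_{m\le H^2}a_m\zeta_m(v),\qquad a_m=V^{-1/2}\lambda_f(m)\,e(mx_0)\,F(m/H).$$
Since $V\ge H^{2/5}$, we have $\max_m|a_m|\ll H^{1/8-1/5}\to0$. The bounds \eqref{e:decay} and \eqref{e:regular} control the small and large values of $m/H$ uniformly, so
$$\sum_m|a_m|^2\longrightarrow\Sigma:=\int_0^\infty|F(u)|^2\,d\nu(u).$$
In particular $\sum_m|a_m|\ll H$, by Cauchy--Schwarz.

Let $\zeta_m^*$ be independent and uniformly distributed on the unit circle, and fix $K\ge1$. Eventually $H^2\le N^\theta$, with $\theta$ as in Proposition \ref{p:indep}. Expand the $K$th power of the real part. A monomial in which the total exponent of every $\zeta_m$ is zero equals one, and that proposition applies to all the others. Hence
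$$\E\Big(\Re\sum_ma_m\zeta_m\Big)^K-\E\Big(\Re\sum_ma_m\zeta_m^*\Big)^K\ll_KH^KN^{-\theta}\longrightarrow0.$$
The sum of independent variables has mean zero and variance tending to $\Sigma/2$. Each of its higher cumulants is $O(\sum_m|a_m|^3)=o(1)$. So its moments tend to those of a centred Gaussian with variance $\Sigma/2$. The method of moments now gives convergence of the finite-dimensional distributions of $Z$.

The case $K=2$ of this computation shows that $\E|Z(z)|^2\ll1$ uniformly on compact sets. Now $Z$ is a Laplace eigenfunction with bounded eigenvalue in case (M), and $y^{-k/2}Z$ is holomorphic in case (H). Either way, its $C^1$ norm on $B'$ is bounded by a constant times its $L^2$ norm on a larger ball. Markov's inequality and the Arzel\`a--Ascoli theorem give tightness, which completes the proof.
\end{proof}

\begin{remark}
If $\nu$ is a multiple of Lebesgue measure, then in case (M) the covariance of $\RR(G)$ is a multiple of the spherical function, and the limit is the isotropic random wave on $\H$. We cannot prove that $\nu$ has this form, and we do not need to.
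\end{remark}

\subsection{The support of the limit}

\begin{lemma}\label{l:support}
The support of the law of $G$ in $C(B',\C)$ contains the complex linear span of the functions $\kappa_u$ with $u\in\supp\nu$.
\end{lemma}

\begin{proof}
The support of a centred Gaussian measure on a separable real Banach space is the common kernel of the continuous linear functionals of variance zero (see \cite[Section 3.6]{bogachev}). Every real functional on $C(B',\C)$ has the form $\Re L$ for a complex measure $L$ on $B'$. Its variance is $\frac12\int|L(\kappa_u)|^2d\nu(u)$. If this vanishes, then by continuity $L(\kappa_u)=0$ for all $u\in\supp\nu$.
\end{proof}

\begin{lemma}\label{l:many}
For every $M\ge1$ there is a $U\ge1$ such that $\supp\nu$ contains at least $M$ points of $[U,2U]$.
\end{lemma}

\begin{proof}
For a prime $\ell\ne p$ and any $m$, the Hecke relations give
$$\lambda_f(m)=\lambda_f(\ell)\lambda_f(\ell m)-\lambda_f(\ell^2m).$$
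Hence $\lambda_f(m)^2\ll_\ell\lambda_f(\ell m)^2+\lambda_f(\ell^2m)^2$. Passing to the limit, we obtain
$$\int\varphi(u)\,d\nu(u)\ll_\ell\int\big(\varphi(u/\ell)+\varphi(u/\ell^2)\big)\,d\nu(u)$$
for all non-negative $\varphi\in C_c(0,\infty)$ and all primes $\ell$ with at most one exception. Fix $u_0\in\supp\nu\cap[1,2]$. For each such prime, $\ell u_0$ or $\ell^2u_0$ lies in $\supp\nu$.

Choose $Y\ge1$ so that $[Y,\sqrt2\,Y]$ contains at least $2M+1$ primes. One of the two alternatives occurs for $M$ of them. We take $U=Yu_0$ in the first case and $U=Y^2u_0$ in the second.
\end{proof}

We have no control over the position of these points. The next lemma shows that none is needed.

\begin{lemma}\label{l:dense}
Given $h$, $B$ and $\eps'>0$, there is an $M$ with the following property. For any $M$ distinct points $u_1,\dots,u_M\in[1,2]$, there are $c_1,\dots,c_M\in\C$ such that
$$\sup_{z\in B}\Big|\RR\Big(\sum_jc_j\kappa_{u_j}(z)\Big)-y^{k/2}h(z)\Big|<\eps'.$$
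\end{lemma}

\begin{proof}
Suppose not. By the Hahn--Banach theorem, for every $M$ there is a measure $L_M$ on $B$ of total variation one, real in case (M), such that $|L_M(y^{k/2}h)|\ge\eps'$ and $u\mapsto L_M(\kappa_u)$ has $M$ distinct zeros in $[1,2]$. Let $L$ be the weak-$*$ limit of a subsequence. Then $L(y^{k/2}h)\neq0$.

The functions $u\mapsto L_M(\kappa_u)$ are holomorphic and locally uniformly bounded on $\Re u>0$. Along the subsequence they converge locally uniformly to $L(\kappa_u)$. Since their number of zeros in $[1,2]$ tends to infinity, Hurwitz's theorem shows that $L(\kappa_u)=0$ identically.

In case (H), it follows that the entire function $u\mapsto L(y^{k/2}e(uz))$ vanishes. So $L$ annihilates $y^{k/2}z^j$ for all $j\ge0$. As $B$ is a Euclidean disc, $h$ is a uniform limit of polynomials on it. Thus $L(y^{k/2}h)=0$, a contradiction.

In case (M), the measure $L$ is real, so it also annihilates each $\overline{\kappa_u}$. Write $\lambda_0=\frac14+t_0^2$ and $s=\frac12+it_0$. For $x'\in\R$ we have the absolutely convergent integral
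$$\Big(\frac y{|z-x'|^2}\Big)^s=\frac{2\pi^s}{\Gamma(s)}\int_0^\infty u^{it_0}\Big(e(-ux')\kappa_u(z)+e(ux')\overline{\kappa_u(z)}\Big)\,du.$$
Hence $L$ annihilates these powers of the Poisson kernel. Their span is dense, for locally uniform convergence, in the space of functions with eigenvalue $\lambda_0$. Indeed, each angular Fourier component about $i$ of such a function is the Poisson transform of a multiple of a character of the boundary circle \cite[Introduction, \S4]{helgason}. Thus $L(h)=0$, again a contradiction.
\end{proof}

\subsection{Conclusion}
We can now prove Proposition \ref{p:key}. Suppose that it fails for $\delta_1=1/j$, for every $j\ge4$. The counterexamples form a sequence of triples $(f,H,x_0)$ satisfying \eqref{e:seq}. Pass to a subsequence as in Section \ref{s:gauss}, with limiting measure $\nu$.

Put $\eps'=\eps\min_{z\in B}y^{k/2}$. Take $M$ from Lemma \ref{l:dense}, and then $U$ from Lemma \ref{l:many}. There are distinct $u_1,\dots,u_M\in[1,2]$ with $Uu_i\in\supp\nu$ for each $i$. By \eqref{e:scale}, $\kappa_{Uu_i}(z/U)=U^{-1/2}\kappa_{u_i}(z)$. Let $B'=B/U$. Lemmas \ref{l:support} and \ref{l:dense} show that the open set
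$$\Omega=\Big\{F\in C(B',\C):\ \sup_{z\in B}\big|\RR\big(F(z/U)\big)-y^{k/2}h(z)\big|<\eps'\Big\}$$
meets the support of the law of $G$. Therefore $G\in\Omega$ with some probability $q>0$.

By Proposition \ref{p:clt}, we eventually have $Z\in\Omega$ for at least $(q/2)N/Q$ values of $v$. For each of them, \eqref{e:fZ} shows that $g=\sigma_vg_{x_0,UH}$ satisfies \eqref{e:approx} with $c=(H/V)^{1/2}$. Once $j>\max(U,2/q)$, this contradicts the choice of the $j$th triple. This proves Proposition \ref{p:key}, and with it Theorems \ref{t:nodal} and \ref{t:approx}. \qed

\begin{thebibliography}{99}

\bibitem{ABL} M. Abert, N. Bergeron and E. Le Masson, \emph{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.

\bibitem{assing} E. Assing, \emph{On the size of $p$-adic Whittaker functions}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{berry} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977).

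\bibitem{bogachev} V. I. Bogachev, \emph{Gaussian measures}, American Mathematical Society, 1998.

\bibitem{BS} E. Bogomolny and C. Schmit, \emph{Percolation model for nodal domains of chaotic wave functions}, Phys. Rev. Lett. 88 (2002).

\bibitem{bourgain} J. Bourgain, \emph{On toral eigenfunctions and the random wave model}, Israel J. Math. 201 (2014).

\bibitem{BW} J. Buckley and I. Wigman, \emph{On the number of nodal domains of toral eigenfunctions}, Ann. Henri Poincar\'e 17 (2016).

\bibitem{BH} C. J. Bushnell and G. Henniart, \emph{The local Langlands conjecture for $\GL(2)$}, Springer, 2006.

\bibitem{deligne} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES 43 (1974).

\bibitem{EGP} A. Enciso, A. Garc\'ia-Ruiz and D. Peralta-Salas, \emph{Local limits of high energy eigenfunctions on integrable billiards}, arXiv:2502.01291.

\bibitem{fischer} M. Fischer, \emph{$L^4$-norms of automorphic forms in the depth aspect}, arXiv:2602.19646.

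\bibitem{FGKM} \'E. Fouvry, S. Ganguly, E. Kowalski and P. Michel, \emph{Gaussian distribution for the divisor function and Hecke eigenvalues in arithmetic progressions}, Comment. Math. Helv. 89 (2014).

\bibitem{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).

\bibitem{helgason} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{JJ} S. U. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018).

\bibitem{KS} H. Kim and P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, Appendix 2 to H. Kim, J. Amer. Math. Soc. 16 (2003).

\bibitem{NS} F. Nazarov and M. Sodin, \emph{On the number of nodal domains of random spherical harmonics}, Amer. J. Math. 131 (2009).

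\bibitem{RR} G. Ricotta and E. Royer, \emph{Kloosterman paths of prime powers moduli}, Comment. Math. Helv. 93 (2018).

\bibitem{saha} A. Saha, \emph{Hybrid sup-norm bounds for Maass newforms of powerful level}, Algebra Number Theory 11 (2017).

\bibitem{zenz} P. Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.

\end{thebibliography}

\end{document}
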